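\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
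\newcommand{\lc}{\mathsf{c}}
\newcommand{\lA}{\mathsf{A}}
\newcommand{\lB}{\mathsf{B}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether the ring of invariants of a linear representation of an algebraic group is finitely generated. This settles a problem of Derksen and Kemper, already for connected solvable groups over $\Q$ acting on one fixed vector space. The proof stores a computation in a cut of the real line. If the computation never halts, the cut determines a valuation which excludes all but the obvious invariants. We also show that it is undecidable whether a line bundle on a smooth projective variety is big, and whether a smooth variety has a non-constant regular function.
\end{abstract}

\title[On Hilbert's Fourteenth Problem]{On Hilbert's Fourteenth Problem and Valuations Determined by Cuts}
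\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a finite-dimensional vector space over $\Q$, let $G\subseteq \GL(V)$ be an algebraic subgroup and let $\Q[V]^G$ be its ring of polynomial invariants. Hilbert's fourteenth problem asks whether this ring is finitely generated. It is if $G$ is reductive. Nagata \cite{nagata} found the first counterexample, and others followed (see e.g.\ \cite{acampo,mukai,totaro}).

The task of telling the two cases apart was raised by Derksen and Kemper, more generally for actions on affine varieties (cf.\ \cite{dk}):

\begin{problem}\label{prob:main}
Find an algorithm which, given $G$ and $V$, determines whether $\Q[V]^G$ is finitely generated.
\end{problem}

For reductive groups, generators are computed by Derksen's algorithm \cite{derksen}. For the additive group, van den Essen \cite{essen} gave a procedure which terminates precisely if the invariant ring is finitely generated. Such procedures were obtained for connected unipotent groups in \cite{dk} and for further non-reductive actions in \cite{kemper}. They do not detect infinite generation, and we know of no earlier undecidability result for Problem~\ref{prob:main}.

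We prove that the required algorithm does not exist. In the following statement, \emph{halting} refers to a fixed machine with undecidable halting problem (see Fact~\ref{fact:machine}).

\begin{theorem}\label{thm:main}
There are a vector space $V$ over $\Q$ and a computable sequence of connected solvable algebraic subgroups $G_n\subseteq\GL(V)$ with the following properties.
\begin{enumerate}
\item If $n$ is not halting, then $\Q[V]^{G_n}$ is the polynomial ring in $49$ fixed coordinates of $V$.
\item If $n$ is halting, then $\Q[V]^{G_n}$ is not finitely generated.
\end{enumerate}
In particular, finite generation of rings of invariants is undecidable.
\end{theorem}

By extension of scalars, the same groups work over any field of characteristic $0$.

Our strategy loosely resembles that of Krapp, Kuhlmann and Leh\'ericy \cite{kkl}. Building on \cite{jsw}, they obtain a valuation from a cut, and the outcome is governed by whether the cut is realised by a limit point (see \cite[Proposition~3.2, Construction~4.2, Theorem~4.5]{kkl}). We let a cut carry the entire run of a machine. If the run never halts, the cut is a limit point of a certain orbit, and it yields a valuation which rules out further invariants. If the run halts, the cut lies in a gap, and invariants appear. The cuts in \cite{kkl} are algebraic and the valuation ring arises as a stabiliser. Here the valuation arises as a limit.

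Section~\ref{sec:prelim} states the two external results on which Theorem~\ref{thm:main} depends. In Section~\ref{sec:rings} we attach a graded ring of invariants to a symmetric Cartan matrix and study the cone $\KK$ of those valuations, induced by the grading, which are non-negative on it. A Weyl group acts on $\KK$. Weyl groups were used in a similar way by Mukai \cite{mukai} for Nagata's rings and by Cantat and Oguiso \cite{cantat} for cones of divisors. Section~\ref{sec:cuts} is the core of the proof: it is undecidable whether a rational subspace meets $\KK$ non-trivially (see Theorem~\ref{thm:cone}). We deduce Theorem~\ref{thm:main} in Section~\ref{sec:inv}. Section~\ref{sec:concl} contains consequences for separating invariants, bounded polynomials and line bundles, and Section~\ref{sec:questions} lists some remaining questions.

\section{General Preliminaries}\label{sec:prelim}

We write $\N=\{1,2,\ldots\}$. For a finite set $I$, the standard basis of $\R^I$ is $(\varepsilon_k)_{k\in I}$ and the standard scalar product is $\gamma\cdot x$. For $J\subseteq I$ we put $\one_J=\sum_{k\in J}\varepsilon_k$, and $\one=\one_I$. The ring of a valuation $v$ is denoted by $\OO_v$.

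Let $\Q[x,y]$ be a polynomial ring in two tuples of variables. A derivation is \textbf{elementary} if it has the form $\sum_j f_j(x)\,\partial/\partial y_j$. Elementary derivations commute and are locally nilpotent. Thus, $r$ of them define an action of $\Ga^r$, whose ring of invariants is their common kernel. This action is linear if all coefficients $f_j$ are linear forms.

Gradings of polynomial rings are always given by assigning degrees to the variables. A $\Z^h$-grading is then the same as a diagonal action of $\Gm^h$. If the derivations are homogeneous, we obtain an action of a semidirect product $\Ga^r\rtimes\Gm^h$. Its ring of invariants is the part of degree $0$ of the common kernel.

\begin{fact}\label{fact:nagata}\emph{(See \cite{nagata}.)}
Let $c_1,\ldots,c_{16}$ be points of the projective plane whose homogeneous coordinates are algebraically independent over $\Q$. If a non-zero ternary form of degree $d$ has multiplicity at least $m\geq1$ at every $c_i$, then $d>4m$.
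\end{fact}

\begin{fact}\label{fact:machine}\emph{(See \cite[Chapter~14]{minsky} and \cite{conway}.)}
There are $N\in\N$, a set $H\subseteq\{0,\ldots,N-1\}$ and $\mu_\nu,\rho_\nu\in\N$ with $\rho_\nu\mid\gcd(\nu,N)$, for $0\leq\nu<N$, such that the following holds. Given $n\in\N$, put
\[n_0=n,\qquad \nu_i=n_i \bmod N,\qquad n_{i+1}=\mu_{\nu_i}n_i/\rho_{\nu_i}.\]
Then it is undecidable, given $n$, whether $\nu_i\in H$ for some $i$.
\end{fact}

This is the usual coding of a universal register machine. One assigns distinct primes to the states and registers, lets $N$ be their product, and stores the contents of the registers as exponents. We fix these data and call $n$ \textbf{halting} if $\nu_i\in H$ for some $i$. Note that the sequence $(n_i)$ of positive integers is infinite even if $n$ is halting.

\section{Graded Rings with Weyl Group Symmetry}\label{sec:rings}

In this section, $I$ is a finite linearly ordered set and $(a_{kl})_{k,l\in I}$ is a symmetric integer matrix with $a_{kk}=-2$ and $a_{kl}\geq0$ for $k\neq l$. We assume that each row has a positive entry. The bilinear form $b(x,y)=\sum a_{kl}x_ky_l$ is preserved by the reflections
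\[s_k(x)=x+b(x,\varepsilon_k)\varepsilon_k.\]
Thus, $s_k$ replaces $x_k$ by $\sum_{l\neq k}a_{kl}x_l-x_k$ and fixes the other coordinates. Let $W$ be the group generated by the $s_k$. A subset $J\subseteq I$ is a \textbf{block} if $a_{kl}=0$ whenever $k\in J$ and $l\notin J$.

\subsection{Mutations}

The ring below is an upper bound in the sense of Berenstein, Fomin and Zelevinsky \cite{bfz}. Its automorphisms are a version of the cluster realisations of Weyl groups in \cite{iio,mot}. We verify directly what we need.

\begin{construction}\label{constr:ring}
Let $\mathcal Z=\{X_k,Y_k\mid k\in I\}$ be a set of indeterminates. We say that $X_k$ and $Y_k$ \textbf{lie over} $k$. Take a further indeterminate $\lambda_Z$ for each $Z\in\mathcal Z$. Let $A$ be the Laurent polynomial ring over $\Q$ in all these indeterminates, $F$ its field of fractions, and $A_Z$ the Laurent polynomial ring in all indeterminates except $Z$. Put
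\[M_k^+=\prod_{l<k}X_l^{a_{kl}}\prod_{l>k}Y_l^{a_{kl}},\qquad M_k^-=\prod_{l<k}Y_l^{a_{kl}}\prod_{l>k}X_l^{a_{kl}}.\]
For $Z$ lying over $k$, let
\[E_Z=M_k^++\lambda_ZM_k^-,\qquad R_Z=A_Z[Z,E_Z/Z].\]
Finally, let $R=\bigcap_{Z\in\mathcal Z}R_Z$. We grade these rings by $\Z^I$, setting $\deg X_k=\deg Y_k=\varepsilon_k$ and $\deg\lambda_Z=0$. The part of $R$ of degree $\gamma$ is denoted by $R_\gamma$.
\end{construction}

Sorting by powers of $Z$, we obtain
\begin{equation}\label{eq:RZ}
R_Z=\bigoplus_{i\geq0}A_ZZ^i\ \oplus\ \bigoplus_{i>0}A_ZE_Z^iZ^{-i}.
\end{equation}
Hence, $R_Z/ZR_Z$ is the polynomial ring in the class of $E_Z/Z$ over $A_Z/E_ZA_Z$. The latter is the Laurent polynomial ring in the indeterminates other than $Z$ and $\lambda_Z$. So $Z$ is a prime element of the noetherian domain $R_Z$, and it defines a discrete valuation $v_Z$ on $F$. Since $A=R_Z[1/Z]$, we have
\begin{equation}\label{eq:R}
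R=\{f\in A\mid v_Z(f)\geq0\text{ for all }Z\in\mathcal Z\}.
\end{equation}
Moreover, $v_Z(E_{Z'})=0$ for $Z'\neq Z$, because $Z$ divides at most one of the two terms of $E_{Z'}$ and only one of them involves $\lambda_{Z'}$.

Fix $k\in I$ and write $E=E_{X_k}$, $E'=E_{Y_k}$ and $\varrho=\lambda_{Y_k}/\lambda_{X_k}$. Let $\sigma_k$ be the substitution which interchanges $\lambda_{X_k}$ and $\lambda_{Y_k}$, maps
\[X_k\mapsto E'/Y_k,\qquad Y_k\mapsto E/X_k,\]
\[\lambda_{X_l}\mapsto\lambda_{X_l}\varrho^{-a_{kl}}\quad(l<k),\qquad \lambda_{Y_l}\mapsto\lambda_{Y_l}\varrho^{a_{kl}}\quad(l>k),\]
and fixes all other indeterminates. It interchanges $E$ and $E'$ and inverts $\varrho$. It is therefore an involutive automorphism of $F$.

\begin{proposition}\label{prop:mutation}
For any $k\in I$ we have $\sigma_k(R)=R$.
\end{proposition}

\begin{proof}
Consider the rings $R_{X_k}[1/E']$, $R_{Y_k}[1/E]$ and, for each $Z$ not lying over $k$, the ring $R_Z[1/(EE')]$. An element of their intersection lies in $A[1/E']\cap A[1/E]=A$, and every $v_Z$ is non-negative on it. By \eqref{eq:R}, the intersection is $R$. It suffices to show that $\sigma=\sigma_k$ permutes these rings.

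We have $\sigma(Y_k)=E/X_k$, $\sigma(E'/Y_k)=X_k$, $\sigma(X_k)=E'/Y_k$ and $\sigma(E)=E'$. Hence, $\sigma$ interchanges the first two rings.

Now let $Z$ lie over $l\neq k$, and let $S=A_Z[Z,1/(EE')]$. Then $\sigma(S)=S$ and $R_Z[1/(EE')]=S[E_Z/Z]$. Put $a=a_{kl}$ if $l>k$ and $a=-a_{kl}$ if $l<k$. The monomials $M_l^\pm$ are units of $S$, and
\[\sigma(M_l^+/M_l^-)=(E'/E)^{a}\,M_l^+/M_l^-.\]
If $Z$ divides $M_k^+$, then $E'/E\equiv\varrho$ modulo $ZS$ and $\sigma(\lambda_Z)=\varrho^a\lambda_Z$. If $Z$ divides $M_k^-$, then $E'/E\equiv1$ and $\sigma(\lambda_Z)=\lambda_Z$. If $Z$ divides neither, then $a=0$ and $\sigma(\lambda_Z)=\lambda_Z$. In all cases,
\[\sigma(E_Z/M_l^-)\equiv\frac{\sigma(\lambda_Z)}{\lambda_Z}\cdot E_Z/M_l^-\pmod{ZS}.\]
Thus, $\sigma(E_Z/Z)\in S[E_Z/Z]$. As $\sigma$ is an involution, it maps this ring onto itself.
\end{proof}

\subsection{The Cone of Valuations}

Any $x\in\R^I$ determines a valuation $v_x$ on $F$. For $f\in A\setminus\{0\}$, the value $v_x(f)$ is the minimum of $\gamma\cdot x$ over the degrees $\gamma$ of the non-zero homogeneous components of $f$. Let
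\[\Delta=\{\gamma\in\Z^I\mid R_\gamma\neq0\},\qquad \KK=\{x\in\R^I\mid R\subseteq\OO_{v_x}\}.\]
Then $\Delta$ is an additive monoid, and $x\in\KK$ if and only if $\gamma\cdot x\geq0$ for all $\gamma\in\Delta$. In particular, $\KK$ is a closed convex cone.

Part (2) of the next proposition is the familiar sign property of imaginary cones (cf.\ \cite{dyer}).

\begin{proposition}\label{prop:cone}
Let $J\subseteq I$ be a non-empty block.
\begin{enumerate}
\item $\KK$ is $W$-invariant and contained in $\R_{\geq0}^I$.
\item For any $x\in\KK$ we have $\sum_{k,l\in J}a_{kl}x_kx_l\geq0$.
\item If $\sum_{l\in J\setminus\{k\}}a_{kl}\geq2|J|$ for all $k\in J$, then $\one_J\in\KK$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $X_k\in R$, we have $\varepsilon_k\in\Delta$. The elements $\sigma_k(X_k)$ and $\sigma_k(Y_k)$ have degree $\sum_{l\neq k}a_{kl}\varepsilon_l-\varepsilon_k$. So $\sigma_k$ acts on degrees by the transpose of $s_k$. By Proposition~\ref{prop:mutation}, this transpose preserves $\Delta$.

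(2) Let $x'$ be the projection of $x$ to $\R^J$. By (1), its $W$-orbit lies in $\R^J_{\geq0}$. Given $\delta>0$, choose $y$ in this orbit such that $\one\cdot y\leq\one\cdot x'$ and $\one\cdot y$ is within $\delta$ of its infimum over the orbit. Then $b(y,\varepsilon_k)=\one\cdot s_k(y)-\one\cdot y\geq-\delta$ for all $k$. Therefore
\[b(x',x')=b(y,y)=\sum_k y_k\,b(y,\varepsilon_k)\geq-\delta\,(\one\cdot x').\]
Now let $\delta$ tend to $0$.

(3) Let $0\neq f\in R_\gamma$. Let $h\geq0$ be minimal such that, in every monomial of $f$, every variable lying over an element of $J$ has exponent at least $-h$. For $l\in J$, the exponents of $X_l$ and $Y_l$ in such a monomial add up to $\gamma_l$. So the exponent of $X_l$ lies in $[-h,\gamma_l+h]$, and in particular $\gamma_l\geq-2h$. If $h=0$, this gives $\gamma\cdot\one_J\geq0$.

Suppose that $h>0$ and that the exponent $-h$ is attained by $Z$, lying over $k\in J$. Put $\ell=\lambda_ZM_k^-/M_k^+$. By \eqref{eq:RZ}, the coefficient of $Z^{-h}$ in $f$ is a non-zero multiple of $(1+\ell)^h$. Since $A_Z$ has a basis of monomials over $\Q[\ell^{\pm1}]$, two monomials of $f$ have quotient $\ell^{h'}$ with $h'\geq h$. For $l\in J\setminus\{k\}$, their exponents of $X_l$ differ by $a_{kl}h'$. Hence, $\gamma_l+2h\geq a_{kl}h$. Summing over $J$ yields
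\[\gamma\cdot\one_J\geq h\Big(\sum_{l\in J\setminus\{k\}}a_{kl}-2|J|\Big)\geq0.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:dual}
Let $L\subseteq\R^I$ be a rational subspace. Then $\KK\cap L=\{0\}$ if and only if there are $\gamma\in\Delta$ and $s\in\N$ with $\gamma+s\one\in L^\perp$.
\end{lemma}

\begin{proof}
If $0\neq x\in\KK\cap L$, then $(\gamma+s\one)\cdot x>0$ for all $\gamma\in\Delta$ and $s\in\N$. Conversely, suppose that $\KK\cap L=\{0\}$. The restrictions to $L$ of the elements of $\Delta$ then generate a convex cone in $L^*$ with trivial dual. This cone is all of $L^*$. So the restriction of $-\one$ is a non-negative combination of finitely many of them. As all data are rational, the coefficients can be chosen rational. It remains to clear denominators.
\end{proof}

\subsection{Realisation by Derivations}

Let $P$ be the polynomial ring over $\Q$ in the variables $Z\in\mathcal Z$ and in three further variables $u_Z,u_Z',u_Z''$ for each $Z$. For $Z$ lying over $k$, consider the elementary derivation
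\[D_Z=-M_k^-\frac{\partial}{\partial u_Z}+M_k^+\frac{\partial}{\partial u_Z'}+Z\frac{\partial}{\partial u_Z''}.\]
Derivations with monomial coefficients of this kind go back to Roberts' example \cite{roberts}. Let $\widetilde R$ be the common kernel of the $D_Z$. It contains
\[p_Z=Zu_Z+M_k^-u_Z'',\qquad q_Z=Zu_Z'-M_k^+u_Z''.\]

Let $\delta_k=\deg M_k^\pm$. We give $Z,u_Z,u_Z',u_Z''$ the degrees $\varepsilon_k,-\varepsilon_k,-\varepsilon_k,-\delta_k$ and the \textbf{weights} $1,\ \one\cdot\delta_k,\ \one\cdot\delta_k,\ 1$. All weights are positive, and $D_Z$ is homogeneous for both gradings. The elements $p_Z$ and $q_Z$ are homogeneous of degree $0$ and of positive weight.

\begin{proposition}\label{prop:kernel}
For any $\gamma\in\Z^I$, we have $\widetilde R_\gamma\neq0$ if and only if $\gamma\in\Delta$.
\end{proposition}

\begin{proof}
After inverting all $Z\in\mathcal Z$, we may use $p_Z,q_Z,u_Z''$ as coordinates. In these, $D_Z=Z\,\partial/\partial u_Z''$. Hence, $\widetilde R$ consists of those $f\in\Q[Z^{\pm1},p_Z,q_Z\mid Z\in\mathcal Z]$ for which $\ord_Zf\geq0$ for all $Z$, where $\ord_Z$ is the $Z$-adic valuation of $P$. Note that $\ord_Z$ vanishes on all $p_{Z'}$ and $q_{Z'}$.

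Embed $F$ into the field of fractions of $P$ by $\lambda_Z=q_Z/p_Z$. Then
\[E_Z/Z=(M_k^+u_Z+M_k^-u_Z')/p_Z,\]
so $\ord_Z$ is non-negative on $R_Z$. Modulo $Z$, each of the elements $E_Z/Z$ and $\lambda_{Z'}$, for $Z'\neq Z$, depends non-trivially on its own triple of new variables and on no other triple. Their residues are therefore algebraically independent over $\Q(\mathcal Z\setminus\{Z\})$. Thus, $R_Z/ZR_Z$ embeds into the residue field of $\ord_Z$, and $\ord_Z$ restricts to $v_Z$.

By \eqref{eq:R}, multiplying a non-zero element of $R_\gamma$ by a high power of $\prod_Zp_Zq_Z$ gives an element of $\widetilde R_\gamma$. Conversely, if $\widetilde R_\gamma\neq0$, then it contains a non-zero element which is a form in each triple $u_Z,u_Z',u_Z''$, since all derivations are homogeneous in each triple. Dividing it by a suitable monomial in the $p_Z$ gives an element of $R_\gamma$.
\end{proof}

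\section{Valuations Determined by Cuts}\label{sec:cuts}

We now choose the matrix $(a_{kl})$. It will have two blocks, one coming from an increasing and one from a decreasing correspondence between Cantor sets of real numbers. By Proposition~\ref{prop:cone}~(2), the two blocks give cones on opposite sides of one quadric. They can therefore meet only on the quadric, where the two correspondences cross. The passage from monotone graphs to a quadric of signature $(2,2)$ is standard in anti-de Sitter geometry (cf.\ \cite{mess}).

\subsection{Monotone Tables}

We name the integers $-2,-1,0,1,2$ by the \textbf{letters} $\bar\la,\bar\lb,\lc,\lb,\la$. Let $\Pi$ be the free product of five groups of order $2$, generated by these letters. A word is \textbf{reduced} if adjacent letters are distinct. Negating all letters is an automorphism $m\mapsto\ol m$ of $\Pi$.

A letter $s$ acts on $\R\cup\{\infty\}$ by
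\[\zeta\mapsto10s-\frac1{\zeta-10s}.\]
Let $U_s=[10s-3,10s+3]$. The letter $s$ maps the complement of $U_s$ into $U_s$. It is increasing on either side of its pole, and its derivative outside $U_s$ is at most $1/9$. For a non-empty reduced word $m=s_1\cdots s_r$, put
\[U(m)=s_1\cdots s_{r-1}(U_{s_r}),\qquad \iota(m)=s_1\cdots s_{r-1}s_rs_{r-1}\cdots s_1.\]
The sets $U(m)$ are compact intervals with $U(\ol m)=-U(m)$. We have $U(m')\subseteq U(m)$ if $m$ is a prefix of $m'$, and the two intervals are disjoint if neither word is a prefix of the other.

The intervals belonging to the prefixes of an infinite reduced word shrink to a real number $\xi$, the \textbf{cut} of that word. For a sequence $(g_t)$ in $\Pi$, we write $g_t\to\xi$ if each prefix of that word is a prefix of the reduced word of $g_t$ for all large $t$. In this case, $g_t(\zeta)$ tends to $\xi$ for every $\zeta\notin\bigcup_sU_s$.

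We lift this action to a lattice. Let $e=(-2,1)$, $f=(3,1)$ and $\Lambda=\Z e+\Z f$. The \textbf{slope} of $(p,q)$ is $p/q$, and $\hat\zeta$ denotes the vector $(\zeta,1)$. Put
\[\omega\big((p,q),(p',q')\big)=(qp'-pq')/5.\]
Then $\omega(e,f)=1$. On two vectors with positive second coordinates, $\omega$ is positive exactly if the first has the smaller slope. The maps $j(p,q)=(q,-p)$ and $\tau(p,q)=(p+10q,q)$ lie in $\SL(\Lambda)$. Indeed, $je=e+f$ and $jf=-2e-f$, and $\tau$ is the identity modulo $2\Lambda$. The letter $s$ is represented by $\tau^sj\tau^{-s}$. Thus, each element of $\Pi$ is represented by a matrix which is unique up to sign, and we denote it by the same symbol.

For $m=s_1\cdots s_r$, let $e_m,f_m$ be the images of $e,f$ under $\pm s_1\cdots s_{r-1}\tau^{s_r}$. The slopes along the segment from $e_m$ to $f_m$ lie in $U(m)\subseteq\R$. We may therefore choose the sign such that both vectors have positive second coordinate. We have
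\[\omega(e_m,f_m)=1,\qquad f_m\equiv f\pmod{2\Lambda},\]
and $\iota(m)$ acts, up to a common sign, by $e_m\mapsto e_m+f_m$ and $f_m\mapsto-2e_m-f_m$.

Finally, equip $\R^2\otimes\R^2$ with the symmetric form
\[\langle p\otimes p',q\otimes q'\rangle=\omega(p,q)\,\omega(p',q').\]
It has signature $(2,2)$ and is invariant under $\SL_2(\R)\times\SL_2(\R)$.

\begin{definition}
A \textbf{table} is a finite set $\TT$ of at least two pairs $(m,m')$ of non-empty reduced words such that the intervals $U(m)$ are pairwise disjoint, and so are the intervals $U(m')$. It is \textbf{increasing} if $U(m)\mapsto U(m')$ preserves the order, \textbf{decreasing} if it reverses the order, and \textbf{monotone} in either case. For $\TT'\subseteq\TT$, let $\Gamma(\TT')\subseteq\Pi\times\Pi$ be the group generated by all $(\iota(m),\iota(m'))$ with $(m,m')\in\TT'$.
\end{definition}

To each pair $(m,m')$ of a monotone table we attach two \textbf{roots}. Abbreviate $e_m\otimes f_{m'}$ by $ef'$, and so on. If the table is increasing, let $\kappa=1$ and take
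\[2ee'+ef'+fe',\qquad ef'+fe'+ff'.\]
If it is decreasing, let $\kappa=-\frac12$ and take
\[2ee'+2ef'+ff',\qquad 2ee'+2fe'+ff'.\]
Let $(\beta_k)_{k\in J}$ be the family of all roots of the table, and put
\[a_{kl}=\kappa\langle\beta_k,\beta_l\rangle,\qquad\theta(x)=\sum_{k\in J}x_k\beta_k.\]

\begin{lemma}\label{lem:table}
Let $\TT$ be a monotone table.
\begin{enumerate}
\item Let $\beta$ be a root of $(m,m')\in\TT$. Suppose that $\{(m,m'),(m_0,m_0')\}$ is a table which is monotone in the same direction as $\TT$. Then $\kappa\langle\beta,\hat\zeta\otimes\hat\zeta'\rangle>0$ for all $\zeta\in U(m_0)$ and $\zeta'\in U(m_0')$.
\item We have $a_{kk}=-2$. For $k\neq l$, the entry $a_{kl}$ is $0$ if both roots belong to the same pair, and it is an integer at least $4$ otherwise.
\item Let $\TT'\subseteq\TT$ and $(g,g')\in\Gamma(\TT')$. There is a product $w$ of reflections $s_k$ belonging to roots of $\TT'$ such that $\theta\circ w=\pm(g\otimes g')\circ\theta$.
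\end{enumerate}
\end{lemma}

\begin{proof}
(1) The root $\beta$ is a sum of tensors $p\otimes p'$, where $p$ and $p'$ have positive second coordinates and slopes in $U(m)$ and $U(m')$. By monotonicity, each product $\omega(p,\hat\zeta)\,\omega(p',\hat\zeta')$ has the sign of $\kappa$.

(2) The only non-zero products among the four basic tensors of one pair are $\langle ee',ff'\rangle=1$ and $\langle ef',fe'\rangle=-1$. Hence, the two roots of a pair are orthogonal. They have square $-2$ in the increasing and $4$ in the decreasing case.

Every root is a sum of at least three basic tensors, counted with multiplicity. For roots of different pairs, $\langle\beta_k,\beta_l\rangle$ is thus a sum of at least nine non-zero integers, all with the sign of $\kappa$. In the decreasing case, all roots are congruent to the isotropic vector $f\otimes f$ modulo $2(\Lambda\otimes\Lambda)$, so this sum is even.

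(3) We have $\theta(s_kx)=\theta(x)+\kappa\langle\theta(x),\beta_k\rangle\beta_k$. So $s_k$ corresponds to the orthogonal reflection in $\beta_k$. The map $\iota(m)\otimes\iota(m')$ is an isometric involution of trace $0$. By the formulas for $\iota(m)$ and $\iota(m')$, the two roots of $(m,m')$ are eigenvectors for the same eigenvalue. They therefore span one of the two eigenspaces. Hence, the product of the two reflections is $\pm\,\iota(m)\otimes\iota(m')$.
\end{proof}

The next result produces a valuation from a limit point. We assume that $J$ is a block of $I$ on which the matrix is the one just defined.

\begin{proposition}\label{prop:limit}
Let $\TT$ be a monotone table, $\TT'\subseteq\TT$, and let $(g_t,g_t')\in\Gamma(\TT')$ with $g_t\to\xi$ and $g_t'\to\xi'$. Then there is $x\in\KK$ with $\theta(x)=\hat\xi\otimes\hat\xi'$ whose non-zero coordinates all belong to roots of $\TT'$.
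\end{proposition}

\begin{proof}
The group $\Pi$ acts faithfully, since no non-empty reduced word fixes $\infty$. As $\SL(\Lambda)$ is discrete, the norms $\|g_t\|$ tend to infinity. After passing to a subsequence, $g_t/\|g_t\|$ converges to a matrix of rank $1$. Its image is $\R\hat\xi$, because $g_t(\zeta)$ tends to $\xi$ for more than one $\zeta$. The same applies to $g_t'$. With $r_t=\|g_t\|\,\|g_t'\|$, the maps $(g_t\otimes g_t')/r_t$ thus converge to
\[y\mapsto\langle y,y_0\rangle\ \hat\xi\otimes\hat\xi'\]
for some pure tensor $y_0\neq0$.

The two roots of any pair span a definite plane, and its orthogonal complement is definite as well. Since $y_0$ is isotropic, it is not orthogonal to all roots.

By Lemma~\ref{lem:table}~(2), we have $\sum_{l\in J\setminus\{k\}}a_{kl}\geq4(|J|-2)\geq2|J|$ for $k\in J$. Proposition~\ref{prop:cone} shows that $\one_J$ and all $s_k(\one_J)$ lie in $\KK$. These vectors span $\R^J$, as $b(\one_J,\varepsilon_k)>0$ for $k\in J$. So one of them, say $x^0$, satisfies $\langle\theta(x^0),y_0\rangle\neq0$.

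Choose $w_t$ for $(g_t,g_t')$ by Lemma~\ref{lem:table}~(3), and let $x^t=w_t(x^0)/r_t\in\KK\cap\R^J$. Along a subsequence, $\theta(x^t)$ converges to a non-zero multiple of $\hat\xi\otimes\hat\xi'$. The linear form $(p,q)\otimes(p',q')\mapsto qq'$ is positive on every root and equals $1$ on $\hat\xi\otimes\hat\xi'$. As the $x^t$ have non-negative coordinates, they are bounded and the multiple is positive. The coordinates which do not belong to roots of $\TT'$ are not changed by $w_t$, so they tend to $0$. A positive multiple of an accumulation point of $(x^t)$ is as required.
\end{proof}

\subsection{The Cut of a Computation}

Recall the data from Fact~\ref{fact:machine}. Put $\lA=\la\bar\la$, $\lB=\lb\bar\lb$ and $\lc_k=\lB^k\lc\lB^{-k}$ for $k\in\Z$. Then $\ol\lA=\lA^{-1}$, $\ol\lB=\lB^{-1}$ and $\ol{\lc_k}=\lc_{-k}$. Let $\la^{[r]}$ and $\lb^{[r]}$ be the alternating words $\la\bar\la\la\cdots$ and $\lb\bar\lb\lb\cdots$ of length $r$. For $r\geq1$ we have
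\begin{equation}\label{eq:dihedral}
\iota(\la^{[r]})\,\iota(\bar\la)=\lA^r,\qquad\iota(\lb^{[r]})\,\iota(\bar\lb)=\lB^r.
\end{equation}

Powers of $\lA$ will store the numbers $n_i$, and the words $\lc_k$ will serve as markers carrying the residues $\nu_i$. The first table updates the markers, and the second one performs the multiplications.

Let $T=4N$ and $T'=2T^2$. For $0\leq\nu<N$ and $0\leq i<2N$, define
\[\psi_\nu(i)=\begin{cases}N+\nu,&\text{if }i<N,\\(i+\nu)\bmod N,&\text{if }i\geq N,\end{cases}\qquad\varphi_\nu(i)=T(i+1)-\psi_\nu(i).\]
The function $\varphi_\nu$ is strictly increasing, and $0<2\varphi_\nu(i)<T'$. For $k=Tr+i$ with $r\in\Z$ and $0\leq i<2N$, put
\[\chi_\nu(k)=-T'r-\varphi_\nu(i).\]
Note that $\chi_\nu(k)\equiv\psi_\nu(i)\pmod T$.

Let $d_\nu=\la^{[2\nu]}$ if $2\nu<N$, and $d_\nu=\la^{[2N-2\nu-1]}$ otherwise. These are the $N$ words $\la^{[r]}$ with $0\leq r<N$. Since $\bar\la\lA^{\nu-N}=\la^{[2N-2\nu-1]}$, we have
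\begin{equation}\label{eq:coset}
\lA^h\in\langle\bar\la,\lA^N\rangle\,d_\nu\qquad\text{whenever }h\equiv\nu\pmod N.
\end{equation}

\begin{construction}\label{constr:tables}
Let $\TT_1$ consist of $(\bar\la,\bar\la)$, $(\la^{[N]},\la^{[N]})$ and the pairs
\[(d_\nu\bar\lb,\,d_\nu\bar\lb),\qquad(d_\nu\lB^i\lc,\,d_\nu\lB^{\varphi_\nu(i)}\lc),\qquad(d_\nu\lb^{[T]},\,d_\nu\lb^{[T']})\]
for $0\leq\nu<N$ and $0\leq i<2N$.

Let $\TT_2$ consist of the following pairs. The \textbf{basic pairs} are the pairs $(m,\ol m)$ with
\[m\in\{\bar\la,\ \la,\ \bar\lb,\ \lb^{[T]}\}\cup\{\lB^i\lc\mid N\leq i<2N\}.\]
For $0\leq\nu<N$, the \textbf{pairs of type} $\nu$ are $\big(\lc_\nu\la^{[\mu_\nu]},\ \ol{\lc_\nu\la^{[\rho_\nu]}}\big)$ and the pairs $(m,\ol m)$ with
\[m\in\{\lc_\nu\bar\la,\ \ \lc_\nu\bar\lb,\ \ \lB^\nu\lc\,\lb^{[T-2\nu]}\}.\]
Let $\TT_2^0$ be obtained from $\TT_2$ by removing all pairs of a type $\nu\in H$.
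\end{construction}

\begin{lemma}\label{lem:monotone}
$\TT_1$ is an increasing table and $\TT_2$ is a decreasing table. For any $\nu\in H$, also $\TT_2^0\cup\{(\lB^\nu\lc,\lB^{-\nu}\lc)\}$ is a decreasing table.
\end{lemma}

\begin{proof}
The interval $U=[-13,13]$ contains $U_{\bar\lb}$, $U_\lc$ and $U_\lb$, and it is disjoint from $U_{\bar\la}$ and $U_\la$. Hence, each $d_\nu$ is increasing on $U$, and the intervals $d_\nu(U)$, $U(\bar\la)$ and $U(\la^{[N]})$ are pairwise disjoint. Both intervals of any pair in $\TT_1$ lie in the same one of these. So we only have to compare pairs with the same $\nu$, and we may delete the prefix $d_\nu$.

The word $\lB$ maps $[-3,13]$ increasingly into itself. Thus, $U(\lB^i\lc)<U(\lB^i\lb)$ for all $i\geq0$. It follows that
\[U(\bar\lb)<U(\lc)<U(\lB\lc)<U(\lB^2\lc)<\cdots,\]
and that $U(\lB^i\lc)<U(\lb^{[r]})$ for $2i<r$. By the properties of $\varphi_\nu$, the table $\TT_1$ is increasing.

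Any family of pairs $(m,\ol m)$ in which no $m$ is a prefix of another is decreasing, as $U(\ol m)=-U(m)$. The table $\TT_2$ arises from such a family by extending the two words of each pair $(\lc_\nu\la,\ol{\lc_\nu\la})$. This only shrinks intervals. The same argument proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:moves}
Let $0\leq\nu<N$ and $h,k,l\in\Z$.
\begin{enumerate}
\item If $h\equiv\nu\pmod N$ and $(k\bmod T)<2N$, then
\[(\lA^h\lc_k\lA^{-h},\ \lA^h\lc_{-\chi_\nu(k)}\lA^{-h})\in\Gamma(\TT_1).\]
\item If $k\bmod T$ and $l\bmod T$ lie in $[N,2N)$, then $(\lc_k\lA^h\lc_l,\ \lc_{-k}\lA^{-h}\lc_{-l})$ lies in the group of the basic pairs.
\item If $k\equiv l\equiv\nu\pmod T$, then $(\lc_k\lA^{\mu_\nu h}\lc_l,\ \lc_{-k}\lA^{-\rho_\nu h}\lc_{-l})$ lies in the group of the basic pairs and the pairs of type $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $k=Tr+i$ with $0\leq i<2N$. By \eqref{eq:dihedral}, the group $\Gamma(\TT_1)$ contains the conjugates by $(d_\nu,d_\nu)$ of $(\lB^T,\lB^{T'})$ and of $(\lc_i,\lc_{\varphi_\nu(i)})$. Hence, it contains the conjugate of $(\lc_k,\lc_{T'r+\varphi_\nu(i)})$. It also contains $(g,g)$ for all $g\in\langle\bar\la,\lA^N\rangle$. Now apply \eqref{eq:coset}.

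(2) The basic pairs give $(\lA,\lA^{-1})$, $(\lB^T,\lB^{-T})$ and $(\lc_i,\lc_{-i})$ for $N\leq i<2N$.

(3) Note that $\iota(\lB^\nu\lc\,\lb^{[T-2\nu]})=\lc_\nu\,\iota(\lb^{[T]})\,\lc_\nu$. By \eqref{eq:dihedral}, the pairs of type $\nu$ give
\[(\lc_\nu\lB^T\lc_\nu,\ \lc_{-\nu}\lB^{-T}\lc_{-\nu})\quad\text{and}\quad(\lc_\nu\lA^{\mu_\nu}\lc_\nu,\ \lc_{-\nu}\lA^{-\rho_\nu}\lc_{-\nu}).\]
For $k=Tr+\nu$ we have $\lc_k\lc_\nu=\lB^{Tr}(\lc_\nu\lB^{-Tr}\lc_\nu)$. So the group contains $(\lc_k\lc_\nu,\lc_{-k}\lc_{-\nu})$, and likewise for $l$. The claim follows from
\[\lc_k\lA^{\mu_\nu h}\lc_l=(\lc_k\lc_\nu)(\lc_\nu\lA^{\mu_\nu}\lc_\nu)^h(\lc_l\lc_\nu)^{-1}\]
and the corresponding identity for the second component.
\end{proof}

From now on, $I=J_1\sqcup J_2$ consists of two blocks carrying the matrices of $\TT_1$ and $\TT_2$. The associated maps are $\theta_1,\theta_2\colon\R^I\to\R^2\otimes\R^2$. The \textbf{halting coordinates} are those belonging to roots of $\TT_2\setminus\TT_2^0$.

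For $n\in\N$, the word $\lc\lA^n\lc$ maps $U_{\bar\lb}$ into $\R$. Let $Q_n$ be the matrix representing it for which $Q_n\hat\zeta$ has positive second coordinate for all $\zeta\in U_{\bar\lb}$. Let $L_n\subseteq\R^I$ be the space of all $x$ whose halting coordinates vanish and which satisfy
\begin{equation}\label{eq:link}
\theta_1(x)=(Q_n\otimes1)\,\theta_2(x).
\end{equation}
This rational subspace can be computed from $n$.

\begin{theorem}\label{thm:cone}
We have $\KK\cap L_n=\{0\}$ if and only if $n$ is halting.
\end{theorem}

\begin{proof}
\textbf{Step 1: the cut.} Let $n_i$ and $\nu_i$ be as in Fact~\ref{fact:machine}. Put $k_0=l_0=0$ and
\begin{align*}
k_{2i+1}&=\chi_0(k_{2i}),& k_{2i+2}&=\chi_{\nu_i}(k_{2i+1}),\\
l_{2i+1}&=\chi_{\nu_i}(l_{2i}),& l_{2i+2}&=\chi_0(l_{2i+1}).
\end{align*}
By induction, these numbers are defined, and modulo $T$ we have
\[k_{2i+1}\equiv N,\qquad l_{2i+1}\equiv N+\nu_i,\qquad k_{2i+2}\equiv l_{2i+2}\equiv\nu_i.\]
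Let $h_{2i}=n_i$ and $h_{2i+1}=-n_i$, and define
\[C_t=\lc_{k_t}\lA^{h_t}\lc_{l_t},\qquad C_t'=\lc_{-k_{t+1}}\lA^{h_t}\lc_{-l_{t+1}}.\]
We have
\[C_{2i}C_{2i+1}=\lc_{k_{2i}}\cdot\lA^{n_i}\lc_{l_{2i}}\lA^{-n_i}\cdot\lA^{n_i}\lc_{k_{2i+1}}\lA^{-n_i}\cdot\lc_{l_{2i+1}}.\]
Applying Lemma~\ref{lem:moves}~(1) to the four factors gives
\begin{equation}\label{eq:first}
(C_{2i}C_{2i+1},\ C_{2i}'C_{2i+1}')\in\Gamma(\TT_1).
\end{equation}
Moreover,
\begin{equation}\label{eq:second}
(C_{t+1},\ C_t')\in\Gamma(\TT_2).
\end{equation}
For $t=2i$, this is Lemma~\ref{lem:moves}~(2), and only basic pairs are used. For $t=2i+1$, it is Lemma~\ref{lem:moves}~(3) with $h=n_i/\rho_{\nu_i}$, and only basic pairs and pairs of type $\nu_i$ are used.

Since $h_t\neq0$ and $l_t\neq k_{t+1}$, the infinite products
\[C_0C_1C_2\cdots,\qquad C_1C_2C_3\cdots,\qquad C_0'C_1'C_2'\cdots\]
alternate between non-trivial elements of the free factors $\langle\lb,\bar\lb,\lc\rangle$ and $\langle\la,\bar\la\rangle$. They thus define infinite reduced words. Let $\xi,\eta,\xi'$ be their cuts. The partial products converge to these cuts, and $\xi=C_0(\eta)$. As $C_0=\lc\lA^n\lc$ and $k_1<0$, we have $\eta\in U_{\bar\lb}$, and $Q_n\hat\eta$ is a positive multiple of $\hat\xi$.

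By \eqref{eq:first}, \eqref{eq:second} and Proposition~\ref{prop:limit}, there are points of $\KK\cap\R^{J_1}$ and of $\KK\cap\R^{J_2}$ with images $\hat\xi\otimes\hat\xi'$ and $\hat\eta\otimes\hat\xi'$. Rescaling the first and adding, we obtain $x^*\in\KK$ which satisfies \eqref{eq:link} and
\[\theta_2(x^*)=\hat\eta\otimes\hat\xi'.\]

\textbf{Step 2: the limit point case.} Suppose that $n$ is not halting. Then all pairs \eqref{eq:second} lie in $\Gamma(\TT_2^0)$. We may therefore apply Proposition~\ref{prop:limit} with $\TT'=\TT_2^0$ and choose $x^*$ with vanishing halting coordinates. Hence, $0\neq x^*\in\KK\cap L_n$.

\textbf{Step 3: the gap case.} Suppose that $n$ is halting, and assume that $0\neq x\in\KK\cap L_n$. By Proposition~\ref{prop:cone}~(2) and the signs of $\kappa$, any $y\in\KK$ satisfies
\[\langle\theta_1(y),\theta_1(y)\rangle\geq0\geq\langle\theta_2(y),\theta_2(y)\rangle.\]
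If $y$ also satisfies \eqref{eq:link}, then the two outer terms are equal and thus vanish. This applies to $x$, $x^*$ and $x+x^*$. We obtain
\begin{equation}\label{eq:orth}
\langle\theta_2(x),\ \hat\eta\otimes\hat\xi'\rangle=0.
\end{equation}

Let $i$ be minimal with $\nu=\nu_i\in H$, and write $k_{2i+2}=Tr+\nu$. By minimality,
\[(g,g')=(C_1\cdots C_{2i+1}\lB^{Tr},\ \ C_0'\cdots C_{2i}'\lB^{-Tr})\in\Gamma(\TT_2^0).\]
The reduced word of $\lB^{-Tr}C_{2i+2}C_{2i+3}\cdots$ begins with $\lB^\nu\lc$, and the reduced word of $\lB^{Tr}C_{2i+1}'C_{2i+2}'\cdots$ begins with $\lB^{-\nu}\lc$. Thus,
\[\zeta=g^{-1}(\eta)\in U(\lB^\nu\lc),\qquad\zeta'=g'^{-1}(\xi')\in U(\lB^{-\nu}\lc).\]
Choose $w$ for $(g,g')^{-1}$ by Lemma~\ref{lem:table}~(3), and let $y=w(x)\in\KK$. The halting coordinates of $y$ vanish, and \eqref{eq:orth} becomes
\[\sum_{k\in J_2}y_k\,\langle\beta_k,\hat\zeta\otimes\hat\zeta'\rangle=0.\]
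By Lemma~\ref{lem:monotone} and Lemma~\ref{lem:table}~(1), the product $\langle\beta_k,\hat\zeta\otimes\hat\zeta'\rangle$ is negative for every root of $\TT_2^0$. Hence, $y$ vanishes on $J_2$, and so does $x$. Now \eqref{eq:link} gives $\theta_1(x)=0$. Since all roots lie in an open half-space and $x$ has non-negative coordinates, $x$ vanishes on $J_1$ as well. This is a contradiction.
\end{proof}

\section{Rings of Invariants}\label{sec:inv}

By Theorem~\ref{thm:cone} and Lemma~\ref{lem:dual}, halting is equivalent to the existence of an element of $\widetilde R$ in certain degrees. We now turn this into a failure of finite generation, and we make the action linear. The latter step follows the idea by which A'Campo-Neuen \cite{acampo} linearised Roberts' example.

\begin{lemma}\label{lem:linear}
Let $B$ be the common kernel of finitely many homogeneous elementary derivations of a graded polynomial ring $\Q[x,y]$. Then $B$ is isomorphic, as a graded $\Q[x]$-algebra, to the common kernel of finitely many homogeneous elementary derivations of some $\Q[x,y,y']$ whose coefficients are polynomials in $x$ of total degree at most $1$.
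\end{lemma}

\begin{proof}
Suppose that one of the derivations $D$ contains a term $x_iM\,\partial/\partial y_j$, where $M$ is a scalar multiple of a non-constant monomial. Adjoin a variable $y'$ of degree $\deg y_j-\deg x_i$, which the old derivations annihilate, and add the derivation
\[D'=\partial/\partial y'-x_i\,\partial/\partial y_j.\]
Its kernel is generated by $y_j+x_iy'$ and the variables other than $y_j$ and $y'$. Setting $y'=0$ maps this kernel isomorphically onto $\Q[x,y]$ and commutes with the old derivations. So the new common kernel is isomorphic to $B$.

It does not change if we replace $D$ by the homogeneous derivation $D+MD'$. This replaces the given term by $M\,\partial/\partial y'$, whose coefficient has smaller total degree. After finitely many such steps, no term of total degree above $1$ remains.
\end{proof}

Next we recall Nagata's ring \cite{nagata}. In order to stay over $\Q$, we treat the coordinates of the sixteen points as variables.

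\begin{construction}\label{constr:nagata}
For $1\leq i\leq16$, take variables $t_i$ and $y_i$ and a triple of variables $c_i$. Let $c$ denote the $48$ variables in these triples. Choose a basis of the $\Q(c)$-vector space of all $(b_1,\ldots,b_{16})$ with $\sum_ib_ic_i=0$, consisting of vectors with entries in $\Q[c]$. Let $S\subseteq\Q[c,t,y]$ be the common kernel of the corresponding elementary derivations $\sum_ib_it_i\,\partial/\partial y_i$.

These derivations are homogeneous with respect to the total degree $d$ in $y$ and the total degrees $d_i$ in the pairs $(t_i,y_i)$. For integers $m\geq0$ and $s$, let $S_{m,s}$ be the part of $S$ with $d=4m+s$ and $d_1=\cdots=d_{16}=d-m$.
\end{construction}

\begin{lemma}\label{lem:nagata}
We have $S_{0,0}=\Q[c]$. For $(m,s)\neq(0,0)$, we have $S_{m,s}\neq0$ if and only if $s\geq1$.
\end{lemma}

\begin{proof}
The first claim is clear. Over $\Q(c)[t^{\pm1}]$, the common kernel is generated by the three coordinates of $\sum_ic_iy_i/t_i$. Up to factors from $\Q(c)$, the elements of $S_{m,s}$ are therefore those expressions
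\[(t_1\cdots t_{16})^{d-m}\ \Phi\Big(\sum_ic_iy_i/t_i\Big)\]
which are polynomial in $t$, where $\Phi$ is a ternary form of degree $d=4m+s$ over $\Q(c)$.

The vectors $c_j$ with $j\neq i$ span $\Q(c)^3$. By Taylor expansion at $c_i$, the $t_i$-adic order of the second factor is thus the multiplicity of $\Phi$ at $c_i$ minus $d$. Hence, the condition is that $\Phi$ has multiplicity at least $m$ at every $c_i$. For $m\geq1$, Fact~\ref{fact:nagata} forces $s\geq1$, and for $m=0$ we have $s=d\geq0$. Conversely, if $s\geq1$, then a non-zero such form exists because
\[\binom{4m+s+2}{2}-16\binom{m+1}{2}=(4s-2)m+\binom{s+2}{2}>0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ring $\widetilde R\otimes_\Q S$ is the common kernel of finitely many elementary derivations of $P[c,t,y]$. These are homogeneous for the degree $\gamma$ and the weight $m$ on $P$, and for the degrees $d,d_1,\ldots,d_{16}$ on $\Q[c,t,y]$. Put $s=d-4m$. Let $B_n\subseteq\widetilde R\otimes S$ be the sum of all homogeneous parts with
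\begin{equation}\label{eq:torus}
d_1=\cdots=d_{16}=d-m,\qquad\gamma+s\one\in L_n^\perp.
\end{equation}
These are homogeneous linear conditions with rational coefficients, computable from $n$. So $B_n$ is the part of degree $0$ for a coarser grading by some $\Z^h$, which is computable from $n$. Writing $\widetilde R_{\gamma,m}$ for the part of degree $\gamma$ and weight $m$, we have
\[B_n=\bigoplus_{m\geq0,\ s\in\Z}\ \ \bigoplus_{\gamma+s\one\in L_n^\perp}\widetilde R_{\gamma,m}\otimes S_{m,s}.\]
Only the constants of $P$ have weight $0$. By Lemma~\ref{lem:nagata}, the part of $B_n$ with $s\leq0$ is therefore $\Q[c]$, and it has $m=s=0$. By Lemma~\ref{lem:nagata}, Proposition~\ref{prop:kernel}, Lemma~\ref{lem:dual} and Theorem~\ref{thm:cone}, there is a non-zero summand with $s\geq1$ if and only if $n$ is halting. In particular, $B_n=\Q[c]$ if $n$ is not halting.

Suppose that $n$ is halting, and fix $\gamma$ and $s\geq1$ occurring in a non-zero summand. Multiplication by powers of some $p_Z$ shows that $\widetilde R_{\gamma,m}\neq0$ for arbitrarily large $m$. So $B_n$ has non-zero homogeneous elements with this $s$ and arbitrarily large $m$. If $B_n$ had finitely many homogeneous generators, there would be a constant $C$ such that $m\leq Cs$ for each generator, and hence for each non-zero homogeneous element. Thus, $B_n$ is not finitely generated.

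Now apply Lemma~\ref{lem:linear} to $\widetilde R\otimes S$ with its grading by $(\gamma,m,d,d_1,\ldots,d_{16})$. Then adjoin a variable $z$ of degree $0$, and multiply the constant term of every coefficient by $z$. We obtain a polynomial ring $\Q[V]$ and $r$ homogeneous elementary derivations whose coefficients are linear forms. None of this depends on $n$. Together with the grading given by \eqref{eq:torus}, the derivations define a linear action of $\Ga^r\rtimes\Gm^h$ on $V$. Let $G_n\subseteq\GL(V)$ be its image. This group is connected and solvable, and equations for it can be computed from $n$ by elimination.

Since the action is linear, $\Q[V]^{G_n}$ is spanned by forms. A form is invariant if and only if setting $z=1$ turns it into an element of the copy of $B_n$ provided by Lemma~\ref{lem:linear}. If $B_n=\Q[c]$, then this copy is also $\Q[c]$, whence $\Q[V]^{G_n}=\Q[c,z]$. In any case, homogenisation shows that $\Q[V]^{G_n}$ maps onto $B_n$. So it is not finitely generated if $n$ is halting.
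\end{proof}

\section{Concluding Remarks}\label{sec:concl}

Two finite substitutes for a generating set are available for arbitrary groups (cf.\ \cite{dk,dkbook}). The invariant ring is the ring of regular functions on a quasi-affine variety. It also contains a finite \textbf{separating set}, which distinguishes any two geometric points that are distinguished by some invariant. Neither can be found effectively.

\begin{corollary}\label{cor:substitutes}
For linear representations of connected solvable groups over $\Q$, the following hold.
\begin{enumerate}
\item No procedure terminates exactly when $\Q[V]^G$ is finitely generated.
\item No algorithm computes the transcendence degree of $\Q[V]^G$, or a quasi-affine variety whose ring of regular functions is $\Q[V]^G$.
\item No algorithm computes a finite separating set.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Otherwise the complement of the set of halting numbers would be recursively enumerable.

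(2) If $n$ is halting, there is a non-zero homogeneous invariant with $s\geq1$. It is transcendental over $\Q[c,z]$, on which $s=0$. So the transcendence degree is $49$ if and only if $n$ is not halting. It equals the dimension of any such quasi-affine variety.

(3) If a separating set lies in $\Q[c,z]$, then every invariant is constant on the fibres of $(c,z)$ and thus lies in $\Q[c,z]$. Hence, a separating set for $G_n$ is contained in $\Q[c,z]$ if and only if $n$ is not halting.
\end{proof}

In real algebra, the counterpart of an invariant ring is the ring of polynomials which are bounded on a semialgebraic set. Its finite generation is studied in \cite{ps,mn}.

\begin{corollary}
It is undecidable whether the $\R$-algebra of polynomials bounded on a given open semialgebraic set, defined over $\Q$, is finitely generated.
\end{corollary}

\begin{proof}
Let $\Omega_n\subseteq V\otimes\R$ be the union of the translates of the open unit ball under $\R^r\rtimes(\R^\times)^h$. A description of $\Omega_n$ is computable by quantifier elimination. Any invariant is bounded on $\Omega_n$. Conversely, a polynomial which is bounded on $\R^r$ is constant, and so is a Laurent polynomial which is bounded on $(\R^\times)^h$. Hence, a polynomial bounded on $\Omega_n$ is constant on every orbit in this open set, and is thus invariant. The algebra in question is therefore $\Q[V]^{G_n}\otimes\R$.
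\end{proof}

We finish with line bundles. The use of split projective bundles below is due to Cutkosky. We need that the tautological bundle $\OO(1)$ on $\mathbb P(\mathcal L_0\oplus\cdots\oplus\mathcal L_r)$ is big if some product of non-negative powers of the $\mathcal L_i$ is big (see \cite[Lemma~2.3.2]{lazarsfeld}).

\begin{theorem}\label{thm:big}
There is a computable sequence of smooth projective varieties over $\Q$, of bounded dimension, with line bundles $\mathcal M_n$ such that the following holds. If $n$ is halting, then $\mathcal M_n$ is big. Otherwise, no positive power of $\mathcal M_n$ has a non-zero section.

In particular, bigness is undecidable, the Iitaka dimension is not computable, and it is undecidable whether a smooth quasi-projective variety has a non-constant regular function.
\end{theorem}

\begin{proof}
The part of $A$ of degree $0$ is the coordinate ring of a torus with coordinates $X_k/Y_k$ and $\lambda_Z$. Restrict the divisorial valuations $v_Z$ to its function field. Their values on the $X_k/Y_k$ show that the restrictions are distinct, have value group $\Z$ and have no centre on the torus. By Abhyankar's inequality, they are again divisorial. Resolution of singularities gives a smooth projective compactification $\mathcal X$ of the torus on which all of them appear as boundary divisors. It does not depend on $n$.

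Let $F_k$ be the divisor of $v_{Y_k}$, let $F(\gamma)=\sum_k\gamma_kF_k$, and let $\partial$ be the sum of the boundary components which belong to no $v_Z$. By \eqref{eq:R}, division by $\prod_kY_k^{\gamma_k}$ gives
\[R_\gamma\cong\bigcup_{i\geq0}H^0\big(\mathcal X,F(\gamma)+i\partial\big).\]
For large $i$, the sections of $F(\one)+i\partial$ include $1$ and all coordinates of the torus. So this divisor is big.

Fix an elliptic curve $\mathcal E$ over $\Q$ with a line bundle $\mathcal A$ of degree $1$ and a non-torsion line bundle $\mathcal N$ of degree $0$. On $\mathcal X\times\mathcal E$, take the direct sum of the line bundles
\[\OO(F(-\one))\boxtimes\mathcal A,\qquad\OO(\partial)\boxtimes\mathcal N,\qquad\OO(F(\pm\alpha))\boxtimes\mathcal N,\]
where $\alpha$ runs through a basis of $\Z^I\cap L_n^\perp$. Let $\mathcal M_n$ be the bundle $\OO(1)$ on the associated projective bundle. For $j\geq1$, the space of sections of $\mathcal M_n^j$ is a direct sum of spaces
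\[H^0\big(\mathcal X,F(\gamma)+i\partial\big)\otimes H^0\big(\mathcal E,\mathcal A^s\otimes\mathcal N^{j-s}\big)\]
with $i,s\geq0$ and $\gamma+s\one\in L_n^\perp$. The second factor vanishes for $s=0$. If $n$ is not halting, then the first factor vanishes for $s\geq1$, by Theorem~\ref{thm:cone} and Lemma~\ref{lem:dual}.

If $n$ is halting, choose $\gamma\in\Delta$ and $s\geq1$ with $\gamma+s\one\in L_n^\perp$. Then $F(2\gamma+\one)+i\partial$ is big for large $i$, and $(2\gamma+\one)+(2s-1)\one\in L_n^\perp$. So some product of non-negative powers of the summands is the exterior product of this big bundle with a bundle of degree $2s-1>0$ on $\mathcal E$. Hence, $\mathcal M_n$ is big.

For the last assertion, note that the ring of regular functions on the total space of $\mathcal M_n^{-1}$ is $\bigoplus_{j\geq0}H^0(\mathcal M_n^j)$.
\end{proof}

\section{Open Questions}\label{sec:questions}

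In Theorem~\ref{thm:main}, the unipotent part of the group is fixed, and the input enters only through the torus. For unipotent groups, finite generation can be confirmed by the procedure of \cite{dk}. So Corollary~\ref{cor:substitutes}~(1) fails for them, and a different reduction would be needed.

\begin{question}
Is it decidable whether the kernel of a locally nilpotent derivation of a polynomial ring over $\Q$ is finitely generated?
\end{question}

The invariant rings in Theorem~\ref{thm:main} always contain $\Q[c,z]$.

\begin{question}
Is it decidable whether a linear representation of an algebraic group over $\Q$ has a non-constant invariant?
\end{question}

Theorem~\ref{thm:big} concerns membership in an open cone of divisor classes. Our argument does not address the closed cones.

\begin{question}
Is it decidable whether a line bundle on a smooth projective variety over $\Q$ is pseudo-effective, or whether it is nef?
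\end{question}

\end{document}
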